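\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\setlist{nosep}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\D}{\mathcal D}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}

\title{\bfseries THE IRREDUCIBILITY THRESHOLD FOR~NODAL~PLANE~CURVES}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\vspace{-3em}

\begin{abstract}
We consider the finitely many plane curves of degree $d$ with $\frac{d(d+3)}2-n$ nodes through $n$ general points. We prove that, as $d\to\infty$, almost all of them are reducible if $n\le(\frac13-\varepsilon)d\log d$ and almost all are irreducible if $n\ge(\frac13+\varepsilon)d\log d$. Thus the Severi degree and the Gromov--Witten invariant are asymptotically equal above this threshold and not below it. When $n$ has order $d\log d$, a typical curve has one large component, whose degree we determine, and almost all of the remaining degree is taken by lines. We also find a discontinuous transition at $n-2d\sim0.01069\ldots\cdot d^{2/3}\log^2d$, where a component of large genus appears. The proofs rest on a description of random floor diagrams of large genus.
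\end{abstract}

\section{Introduction}
Counts of nodal plane curves can be computed by the recursion of Caporaso and Harris~\cite{CH}, by tropical geometry~\cite{Mik}, and by floor diagrams~\cite{BM,FM}. Fomin and Mikhalkin~\cite{FM} proposed to study these counts through the graphs that underlie floor diagrams, and Han and Sun~\cite{HS} recently enumerated the trees that occur in genus zero. We ask what these graphs, and the curves they count, typically look like when degree and genus are both large. As for any random graph, the first question is connectivity. For curves this is irreducibility.

Fix $n=2d+k$ general points in the complex projective plane, where $0\le k\le\binom d2$. The \emph{Severi degree} $S(d,k)$ is the number of curves of degree $d$ through these points with $\delta=\binom d2-k$ nodes. Let $N(d,k)$ be the number of irreducible curves among them. It is the Gromov--Witten invariant $N_{d,g}$ of genus $g=k-d+1$. A \emph{random curve} is one of the $S(d,k)$ curves, chosen uniformly. For quartics the numbers are as follows~\cite[Section~1.2]{FM}.
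\[
\begin{array}{c|ccccccc}
n&8&9&10&11&12&13&14\\\hline
S&105&378&666&675&225&27&1\\
N&0&0&0&620&225&27&1
\end{array}
\]
Reducible curves occur as soon as $\delta\ge d-1$, and irreducible curves as soon as $n\ge3d-1$. For large $d$, both kinds are therefore present for nearly all $n$ between $3d$ and $d^2/2$.

Earlier asymptotic results concern the two ends of this interval. For fixed genus, the growth of $N_{d,g}$ was predicted by Di Francesco and Itzykson~\cite{DFI}, and Guo, Tian, and Xu~\cite{GTX} have proved full asymptotic expansions. For $\delta\le2d-2$, the Severi degree is given by a node polynomial~\cite{FM,KS}. The following theorem locates the point in between at which irreducible curves take over.

\begin{theorem}\label{thm:main}
Fix $\varepsilon>0$ and let $d\to\infty$. Then
\begin{equation}\label{eq:main}
\frac{N(d,k)}{S(d,k)}\longrightarrow
\begin{cases}
0&\text{if }n\le(\frac13-\varepsilon)\,d\log d,\\
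1&\text{if }n\ge(\frac13+\varepsilon)\,d\log d.
\end{cases}
\end{equation}
Moreover, if $n\sim cd\log d$, the following hold with probability tending to one.
\begin{enumerate}[label=\textup{(\roman*)}]
\item For $0<c<\frac16$, a random curve has a component of degree $(6c+o(1))d$, and $(1-6c+o(1))d$ of its components are lines.
\item For $\frac16<c<\frac13$, a random curve is the union of one irreducible curve and $d^{2-6c+o(1)}$ lines.
\end{enumerate}
\end{theorem}

For $d\ge3$, exactly $\binom n2N(d-1,k)$ of the curves consist of a line and one other component. The constant $\frac13$ comes from comparing this number with $N(d,k)$.

\begin{theorem}\label{thm:ratio}
If $k\asymp d\log d$, then $N(d,k)/N(d-1,k)=e^{(6+o(1))k/d}$.
\end{theorem}

In Section~\ref{sec:law} we write marked floor diagrams as words and introduce a probability law on their edges. In Section~\ref{sec:free} we show that a connected diagram of large genus behaves, up to a subexponential factor, as if its edges were independent. In Section~\ref{sec:ratio} we pass between adjacent degrees by sending one unit of weight along a random path, which gives Theorem~\ref{thm:ratio}. Section~\ref{sec:proof} completes the proof of Theorem~\ref{thm:main}. Theorem~\ref{thm:birth} then shows how a component of large genus is created.

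Theorem~\ref{thm:main} is an analogue of the connectivity theorem of Erd\H os and R\'enyi~\cite{ER}, with lines in place of isolated vertices. The closest earlier work is that of Chapuy, Louf, and Walsh~\cite{CLW}, who found a condensation similar to (i) for disconnected Hurwitz numbers of large genus. Estimating ratios of counts by local modifications is a classical method, used for example in~\cite{Kes,BL}. The series $T$ below is the series $DG_2$ of the G\"ottsche--Yau--Zaslow formula~\cite{Got,Tz}, although we do not use that formula.

Throughout, $C$ and $c'$ denote positive absolute constants that may change from line to line. An event holds \emph{with high probability} if its probability tends to one. Limits are taken along arbitrary sequences of parameters, so they are uniform in the stated ranges.

\section{A probability law on edges}\label{sec:law}
We record a marked floor diagram by listing its marked points in order.

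\begin{definition}
A \emph{diagram} of type $(d,k)$ is a word of length $n=2d+k$ with the following letters.
\begin{itemize}
\item The \emph{floors} $1,\ldots,d$ occur once each, in this order.
\item There are $k$ \emph{edges} $(a,b,w)$, with $a<b$ and integral \emph{weight} $w\ge1$. Such an edge leaves $a$, enters $b$, and stands between these two floors.
\item There are $d$ \emph{ends} $*_a$. Such an end leaves $a$, has weight $1$, and stands after floor $a$.
\end{itemize}
We require that the total weight $W_v$ leaving each floor $v$ exceed the total weight entering $v$ by one. The \emph{multiplicity} is $\mu(D)=\prod_ew_e^2$. Let $\D(d,k)$ be the set of diagrams whose edges connect all the floors.
\end{definition}

By \cite[Theorem~1.6 and Corollary~1.9]{FM}, which restate a theorem of~\cite{BM}, the sum of $\mu$ over $\D(d,k)$ is $N(d,k)$, and its sum over all diagrams of type $(d,k)$ is $S(d,k)$. With $A(d,k)=N(d,k)/(2d+k)!$, distributing the points among the components gives
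\begin{equation}\label{eq:exp}
1+\sum_{d\ge1,\,k\ge0}\frac{S(d,k)}{(2d+k)!}x^du^k=\exp\sum_{d\ge1,\,k\ge0}A(d,k)x^du^k.
\end{equation}
Each term in the expansion of the right side counts the curves whose components have prescribed types. A \emph{random diagram} is an element of $\D(d,k)$ chosen with probability proportional to $\mu$.

\emph{Gap} $j$ is the part of the word between floors $j$ and $j+1$. An edge $(a,b,w)$ has \emph{span} $I=\{a,\ldots,b-1\}$, \emph{length} $\ell=|I|$, and \emph{area} $w\ell$. It is \emph{short} if $\ell=1$. The \emph{flux} $F_j$ is the total weight of the edges whose span contains $j$. The balance conditions at the floors are equivalent to the first of the following identities, and summing over $j$ gives the second:
\begin{equation}\label{eq:flux}
F_j=j-\#\{\text{ends }*_a: a\le j\}\quad(1\le j<d),\qquad
\sum_ew_e\ell_e+\sum_{\text{ends }*_a}(d-a)=\binom d2.
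\end{equation}
In particular, all weights are at most $d$.

\begin{example}
The word $1,(1,2,1),2,(2,3,2),3,*_3,*_3,*_3$ lies in $\D(3,2)$. It has multiplicity $4$ and total area $3$. The other eight elements of $\D(3,2)$ have multiplicity $1$, so $N(3,2)=12$.
\end{example}

\begin{lemma}\label{lem:top}
For $1\le r\le d$, we have $N(d+1,k+r)\ge N(d,k)$. In particular, $N(d,k)\ge1$ for $d-1\le k\le\binom d2$.
\end{lemma}

\begin{proof}
Append a floor $d+1$ followed by $r+1$ ends leaving it, and turn the first $r$ old ends into edges of weight one entering it. This map is injective and preserves $\mu$.
\end{proof}

For $0<q<1$, put
\[
f(q)=\sum_{w\ge1}w^2q^w=\frac{q(1+q)}{(1-q)^3},\qquad T(q)=\sum_{\ell\ge1}\ell f(q^\ell).
\]
A \emph{random edge} in gap $i$ is a pair $(I,w)$, where $I\subset\mathbb Z$ is an interval containing $i$, chosen with probability $w^2q^{w|I|}/T(q)$.

\begin{lemma}\label{lem:law}
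\leavevmode
\begin{enumerate}[label=\textup{(\roman*)}]
\item As $z\downarrow0$, the function $z^3f(e^{-z})$ increases to $2$ and $z^3T(e^{-z})$ increases to $\pi^2/3$. Hence $T(q^r)\le r^{-3}T(q)$ for real $r\ge1$.
\item For positive integers $L$ and $w_0$, we have $\PP(\ell=1)\ge6/\pi^2$, $\PP(\ell>L)\le1/L$, and $\PP(w=w_0)\le1-q$.
\item We have $\EE e^{(1-q)w\ell/2}\le C$ and $\EE[w\ell]\asymp(1-q)^{-1}$. For $q\le\frac12$ we have $\EE[w\ell]\le1+Cq$. These bounds remain true, uniformly in $L$, after conditioning on $\ell\le L$.
\end{enumerate}
\end{lemma}

\begin{proof}
The logarithmic derivative of $z^3f(e^{-z})$ is $\frac3z-\frac{2+\cosh z}{\sinh z}$. It is negative, since comparing Taylor coefficients gives $3\sinh z<z(2+\cosh z)$. Summing over $\ell$ proves (i).

Thus $\ell f(q^\ell)\le f(q)/\ell^2$. This gives $f\le T\le\frac{\pi^2}6f$ and the first two bounds in (ii). The third follows from the inequality of arithmetic and geometric means, which gives
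\begin{equation}\label{eq:tau}
\sum_{\ell\ge1}\ell w^2q^{w\ell}=\frac{w^2q^w}{(1-q^w)^2}\le\frac q{(1-q)^2}\le(1-q)T(q).
\end{equation}

The exponential moment in (iii) is $T(\tilde q)/T(q)$ with $\tilde q=qe^{(1-q)/2}\le\sqrt q$. It is bounded because $T\asymp q(1-q)^{-3}$. Short edges have mean area $qf'(q)/f(q)\ge(1-q)^{-1}$, and $T(q)=q+O(q^2)$ gives the bound for small $q$. Finally, the event $\ell\le L$ contains all short edges.
\end{proof}

\section{A comparison with independent edges}\label{sec:free}
We now compare random diagrams with words of independent edges. Define
\[
\theta=\frac kd,\qquad \alpha=\frac1k\binom d2,\qquad \Psi(d,k)=\inf_{0<q<1}T(q)^kq^{-\binom d2}.
\]
For $\alpha>1$, the infimum is attained where $\EE[w\ell]=\alpha$. Unless stated otherwise $q$ has this value, so that $1-q\asymp1/\alpha$. For $\alpha=1$ we have $N=\Psi=1$. By Lemma~\ref{lem:law}(i), for $k\ge1$,
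\begin{equation}\label{eq:Psi}
\Psi(d,k)\le\left(\frac{\pi^2e^3}{648}\,\frac{d^6}{k^3}\right)^k,\quad\text{with equality up to }e^{o(k)}\text{ if }k=o(d^2).
\end{equation}
By~\eqref{eq:flux}, every diagram satisfies, for any $q$,
\begin{equation}\label{eq:tilt}
\mu(D)\le q^{-\binom d2}\prod_ew_e^2q^{w_e\ell_e}.
\end{equation}
Choosing the positions of the floors and ends, the floor of each end, and then each edge, we obtain
\begin{equation}\label{eq:crude}
S(d,k)\le n^{3d}\,\Psi(d,k).
\end{equation}
The factor $n^{3d}$ is exponential in $k$ when $k\asymp d\log d$. For connected diagrams we reduce it by using a spanning tree.

\subsection{The upper bound}
A \emph{pattern} divides the $n$ positions into $d$ floors, $d$ ends, $d-1$ \emph{tree edges}, and $g=k-d+1$ \emph{free edges}, with all edges between the first and last floors. In the \emph{free model} on a pattern, each free edge is a random edge in its gap and each end leaves a uniformly random floor, all independently. A diagram with a chosen spanning tree determines a pattern and an outcome of its free model.

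\begin{proposition}\label{prop:upper}
Let $\alpha>1$, let $\mathcal E\subset\D(d,k)$, and choose a spanning tree in each element of $\mathcal E$. Suppose that, for every pattern, the outcomes arising from $\mathcal E$ have total probability at most $p$. Then
\[
\sum_{D\in\mathcal E}\mu(D)\le(n/d)^{Cd}\,p\,\Psi(d,k).
\]
In particular, $N(d,k)\le(n/d)^{Cd}\Psi(d,k)$.
\end{proposition}

\begin{proof}
There are at most $(en/d)^{3d}$ patterns. Fix one, let $t_v$ be the position of floor $v$, and put
\[
M_v=\max_{u\ne v}\frac{|t_u-t_v|}{|u-v|}\ge1.
\]
We use the covering argument of the Hardy--Littlewood maximal inequality. The floors with $M_v\ge m$ are covered by intervals $[u,u']$ with $u<u'$ and $t_{u'}-t_u\ge m(u'-u)$. In a minimal subcover no point lies in three intervals, so there are at most $4n/m$ such floors. The $i$th largest $M_v$ is therefore at most $4n/i$, and $\prod_vM_v\le(4en/d)^d$.

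Now fix an outcome. Let $Z$ be the sum of $\prod w^2q^{w\ell}$, the product being over the tree edges, over all ways to complete it to a diagram with a spanning tree. Root the tree at floor $d$ and prescribe the number of children of each floor, in at most $4^d$ ways. As in the Pr\"ufer code, repeatedly take the smallest floor $v\ne d$ whose edges to its children have been chosen but whose edge to its parent has not. Balance at $v$ determines the direction and the weight $w$ of that edge. Its length $\ell$ then determines the parent, and it has at most $\ell M_v$ possible positions. By~\eqref{eq:tau}, this step contributes at most $M_v(1-q)T(q)$, whatever the earlier choices were. Since $1-q\le Cn/d^2$,
\[
Z\le4^d(4en/d)^d\bigl(CnT(q)/d^2\bigr)^{d-1}.
\]
The outcome has probability $d^{-d}T(q)^{-g}\prod w^2q^{w\ell}$, with the product over the free edges. By~\eqref{eq:tilt}, the pattern contributes at most $p\,d^dT(q)^gq^{-\binom d2}\max Z$. Since $g+d-1=k$, the proposition follows.
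\end{proof}

\subsection{The lower bound}
\begin{proposition}\label{prop:lower}
If $\theta\to\infty$, then $N(d,k)=\Psi(d,k)e^{o(k)}$.
\end{proposition}

\begin{proof}
The upper bound is Proposition~\ref{prop:upper}. Fix $0<\eta<\frac1{100}$. It suffices to prove that
\[
\log N\ge\log\Psi-Ck\eta\log(1/\eta)-o(k).
\]
If $\alpha\le1+8\eta$, this follows from $N\ge1$ by taking $q=\eta$ in the definition of $\Psi$.

Otherwise, condition the edge law on $\ell\le L=\lceil1/\eta\rceil$. For this proof only, choose $q$ so that the mean area is $(1-6\eta)\alpha\ge1+\eta$. By Lemma~\ref{lem:law}(iii), $q\ge c'\eta$ and $1-q\asymp1/\alpha$. Hence
\begin{equation}\label{eq:qbounds}
T(q)\le Cd^3,\qquad \alpha\log(1/q)\le C\log(1/\eta).
\end{equation}

Choose integers $k_i$ with sum $g$ that vanish unless $\eta d\le i\le(1-\eta)d$ and are proportional to $i$ in this range, up to rounding. In this range $k_i\sim i/((1-2\eta)\alpha)\to\infty$. Put $k_i$ independent edges in gap $i$. By Chebyshev's inequality, with probability at least $\frac12$, the total weight of these edges with each given span is within $\alpha k_i^{2/3}=o(d)$ of its mean. With probability at least $2^{-d}$ this holds in all gaps. On that event the total area is at least $(1-7\eta)\binom d2$. By translation invariance of the edge law, the flux through gap $j$ is at most $\frac{1-6\eta}{1-2\eta}j+o(d)$. It vanishes unless $j$ is within $L$ of the chosen range, so it is always at most $(1-\eta)j$.

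Distribute the $d$ ends as evenly as possible among the last $\lfloor\eta d/2\rfloor$ floors, and write them after floor $d$. They can be ordered in $d^de^{-O(d)}$ ways. At the end of each gap $j$, add one short edge whose weight makes~\eqref{eq:flux} hold. This weight is at least $\eta\min(j,d-j)$, since each of those last floors has at least two ends. We obtain distinct elements of $\D(d,k)$, and the added edges contribute at least $d^{2d}e^{-O(d)}$ to each multiplicity. The normalizing constant of the conditioned law is at least $(1-\eta)T(q)$. Therefore
\[
N(d,k)\ge e^{-O(d)}d^{3d}\bigl((1-\eta)T(q)\bigr)^gq^{-(1-7\eta)\binom d2},
\]
and~\eqref{eq:qbounds} gives the required bound.
\end{proof}

Combining the two propositions gives the comparison we need.

\begin{corollary}\label{cor:transfer}
Let $\theta\to\infty$ and $\alpha>1$, and choose spanning trees by any rule. Suppose that an event has probability at most $e^{-\varepsilon k}$ in the free model on every pattern, for a fixed $\varepsilon>0$. Then a random diagram avoids it with high probability.
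\end{corollary}

\section{Ratios of adjacent counts}\label{sec:ratio}
The error in Proposition~\ref{prop:lower} is far larger than the ratio in Theorem~\ref{thm:ratio}. To estimate that ratio, we modify diagrams directly.

\subsection{Adding an edge or a floor}
\begin{lemma}\label{lem:edge}
If $\theta$ exceeds a suitable constant, then $N(d,k)\le Cd^3N(d,k-1)$. If also $\alpha\ge2$, then $N(d,k+1)\ge c'\alpha^3N(d,k)$.
\end{lemma}

\begin{proof}
Replace an edge of weight $w\ge2$ by two adjacent letters with the same span and with weights summing to $w$. Summed over these weights, the multiplicity is multiplied by
\[
\sum_{w_1+w_2=w}\frac{w_1^2w_2^2}{w^2}=\frac{w^4-1}{30w}\asymp w^3.
\]
In any pattern, the free edges contain at least $(g-3d)/2$ disjoint adjacent pairs. Each pair consists of two short edges with probability greater than $\frac13$. By Corollary~\ref{cor:transfer}, a random diagram has at least $k/10$ such pairs with probability at least $\frac12$. This also holds for $\alpha=1$, when all edges are short. Merging one pair gives $\frac k{20}N(d,k)\le kd^3N(d,k-1)$.

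If $\alpha\ge2$, then $q\ge c'$. By Lemma~\ref{lem:law}(ii), a random edge has $w\ge\max(2,c'\alpha)$ with probability bounded away from zero. By Corollary~\ref{cor:transfer}, a random diagram has $c'k$ such edges with probability at least $\frac12$. Split one of them. Each element of $\D(d,k+1)$ arises in at most $k$ ways, which proves the second bound.
\end{proof}

A \emph{strand} from floor $v$ is a directed path $\pi$ that starts at $v$ and stops with an end. Choose it at random by leaving each floor $u$ along an edge or end of weight $w$ with probability $w/W_u$. Write $\PP_v$ and $\EE_v$ for this law. Induction on $u$ gives
\begin{equation}\label{eq:strand}
\sum_v\PP_v(u\in\pi)=W_u,\qquad \PP_v(u\in\pi)\le\frac{W_u}{W_v}.
\end{equation}
The second bound uses only that the weight leaving each floor is at least the weight entering it. It shows that an edge or end of weight $w$ is used with probability at most $w/W_v$. Let $y(\pi)$ be the number of ends leaving the last floor of $\pi$. Let $y^+(\pi)\ge y(\pi)$ be the number leaving that floor or a later one.

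\begin{lemma}\label{lem:floor}
We have
\begin{multline}\label{eq:floor}
(d+1)N(d+1,k+1)\\
\ge\sum_{D\in\D(d,k)}\mu(D)\sum_{v=1}^d\binom{v+1}2
\exp\EE_v\biggl[3\sum_{e\in\pi}\log\Bigl(1+\frac1{w_e}\Bigr)-\sum_{u\in\pi}\frac1{W_u}+\log\frac{y^+(\pi)}{y(\pi)}\biggr],
\end{multline}
where $e$ runs over the edges of $\pi$ and $u$ over its floors. In particular,
\begin{equation}\label{eq:floorcrude}
N(d+1,k+1)\ge\tfrac16e^{2k/d}N(d,k).
\end{equation}
\end{lemma}

\begin{proof}
Take $D$, a floor $v$, and the sequence $\gamma$ of edges of a strand from $v$. Before $v$, insert a new floor and an edge of weight one from it to $v$. There are at least $\binom{v+1}2$ choices of positions. Raise each weight on $\gamma$ by one. Insert a new end leaving the last floor, in one of at least $y^+$ positions. This gives $D'\in\D(d+1,k+1)$, together with the strand $\pi'$ that follows $\gamma$ from $v$ to the new end.

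All choices can be recovered from $D'$, $\pi'$, and the new floor. The new floor determines $v$, so the sum of $\mu(D')\PP_v(\pi')$ over all choices is at most $(d+1)N(d+1,k+1)$. In $D'$ the strand $\pi'$ has probability $\prod(w_e+1)/\prod(W_u+1)$. In $D$ a strand has edge sequence $\gamma$ with probability $\PP_v(\gamma)=y\prod w_e/\prod W_u$. Hence
\[
\mu(D')\PP_v(\pi')=\mu(D)\frac{\PP_v(\gamma)}y\prod_e\Bigl(1+\frac1{w_e}\Bigr)^3\prod_u\Bigl(1+\frac1{W_u}\Bigr)^{-1}.
\]
Jensen's inequality gives~\eqref{eq:floor}. By~\eqref{eq:strand}, the sum over $v$ of the expectations in~\eqref{eq:floor} is at least $3\sum_ew_e\log(1+1/w_e)-d\ge2k-d$. A second application of Jensen's inequality gives~\eqref{eq:floorcrude}.
\end{proof}

\subsection{Typical diagrams}
To replace the exponent $2$ in~\eqref{eq:floorcrude} by $6$, we need the shape of a random diagram. Let $k_j$ be the number of edges in gap $j$, and let $s_j$ be the total weight of the short edges among them.

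\begin{lemma}\label{lem:typical}
If $k\asymp d\log d$, a random diagram has the following properties with high probability.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\sum_u\bigl|\sum_{\text{edges }e\text{ leaving }u}(1-w_e\ell_e/\alpha)\bigr|=o(k)$ and $\sum_{\text{ends }*_a}(d-a)=o(d^2)$.
\item $\sum_j|k_j-j/\alpha|=o(k)$ and $\sum_j|s_j-6j/\pi^2|=o(d^2)$.
\item $\sum_e1/w_e=o(d)$, where the sum is over the edges.
\item For fixed $\varepsilon>0$, only $o(d)$ ends leave floors that have more than $d^\varepsilon$ ends.
\end{enumerate}
\end{lemma}

\begin{proof}
Here $q\to1$. A random edge has span $I$ with limiting probability $p_I=6/(\pi^2|I|^3)$. Given $I$, the variable $w\ell\log(1/q)$ tends in law to a gamma variable of shape $3$. By Lemma~\ref{lem:law}(iii), it follows that $\alpha\log(1/q)\to3$ and that the mean of $w\ell/\alpha$, given $I$, tends to $1$.

Let $m_{i,I}$ be the number of edges in gap $i$ with span $I$, and let $\alpha X_{i,I}$ be their total area. We claim that, with high probability,
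\begin{equation}\label{eq:lln}
\sum_i\sum_{I\ni i}\bigl(|m_{i,I}-k_ip_I|+|X_{i,I}-k_ip_I|\bigr)=o(k).
\end{equation}
First count only free edges, and only spans with $|I|\le L$ for a fixed $L$. Replace the absolute values by one of the $e^{O(d)}$ choices of signs. In the free model this gives a sum of $g$ independent variables with means $o(1)$ and uniformly bounded exponential moments. It exceeds $\varepsilon k$ with probability exponentially small in $k$. By Corollary~\ref{cor:transfer}, the restricted sum is $o(k)$ with high probability. Each of the totals $\sum m_{i,I}$, $\sum X_{i,I}$, and $\sum k_ip_I$ is at most $k$, and the restricted terms account for at least $(1-1/L-o(1))k$ of each. Letting $L\to\infty$ proves~\eqref{eq:lln}. Together with~\eqref{eq:flux}, this gives (a).

For (b), extend all sequences by zero to $\mathbb Z$, and put $\bar k_j=j/\alpha$ for $1\le j<d$. The numbers $\nu(r)=\sum_{I\ni0,r}p_I/|I|$ form a probability distribution on $\mathbb Z$. By~\eqref{eq:lln}, $\|F/\alpha-\nu*(k_j)\|_1=o(k)$. By (a) and~\eqref{eq:flux}, $\|F/\alpha-\bar k\|_1=o(k)$. Also $\|\nu*\bar k-\bar k\|_1=o(k)$, since each fixed shift changes $\bar k$ by $o(k)$. Now $\nu(0)\ge6/\pi^2>\frac12$, and $\|\nu*z\|_1\ge(2\nu(0)-1)\|z\|_1$ for every summable $z$. This proves the first assertion of (b). The second follows from~\eqref{eq:lln}, as $s_j=\alpha X_{j,\{j\}}$.

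Call an edge \emph{light} if $w\le\sqrt d$. By (b), all but $o(d)$ gaps have $s_j\ge d/\log d$ and $k_j\le\log^2d$, and hence contain a short edge that is not light. Thus a spanning tree with the fewest light edges has $o(d)$ of them. A random edge is light with probability at most $\sqrt d(1-q)\le d^{-1/3}$. In the free model, there are $\varepsilon d$ light edges with probability at most $d^{-(\varepsilon/3-o(1))d}$. Since $k\asymp d\log d$, Corollary~\ref{cor:transfer} shows that there are $o(d)$ light edges in all. The other edges contribute at most $k/\sqrt d$ to the sum in (c).

Finally, at most $d^{1-\varepsilon}$ floors have more than $d^\varepsilon$ ends. In the free model, some set of at most $d^{1-\varepsilon}$ floors receives $\varepsilon'd$ ends with probability at most $4^dd^{-\varepsilon\varepsilon'd}$. Corollary~\ref{cor:transfer} gives (d).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ratio}]
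Fix a small $\eta>0$, put $h=100\eta\theta$, and consider a diagram with the properties in Lemma~\ref{lem:typical}. Call a floor $v\in[\eta d,2\eta d]$ \emph{good} if $s_{v-1}\ge\eta d/2$ and if at most $h$ edges, and no ends, stand in gap $v-1$ or are incident to $v-1$ or $v$.

By (b), there are $(9\eta^2+o(1))k$ edges in the gaps $j\le3\eta d$. By~\eqref{eq:flux}, only $O(d)$ edges have length at least $\eta d$. Each edge is counted for at most five floors $v$. By (a), only $o(d)$ ends leave floors up to $2\eta d$. With the second assertion of (b), these bounds show that there are at least $\eta d/2$ good floors.

Let $v$ be good, so that $W_v\ge\eta d/2$. For a strand from $v$, put $R=\sum_{e\in\pi}1/w_e$. By~\eqref{eq:strand} and (a),
\[
\EE_v\Bigl[R-\sum_{e\in\pi}\frac{\ell_e}\alpha\Bigr]
=\sum_u\frac{\PP_v(u\in\pi)}{W_u}\sum_{\text{edges }e\text{ leaving }u}\Bigl(1-\frac{w_e\ell_e}\alpha\Bigr)=o(\theta).
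\]
Each end is used with probability $O(1/d)$, so (a) also gives $\EE_v\sum_{e\in\pi}\ell_e=d-v-o(d)$. Since $d/\alpha\sim2\theta$, we obtain the first of the following estimates. The second follows from~\eqref{eq:strand} and (c).
\begin{equation}\label{eq:R}
\EE_vR=\Bigl(2-\frac{2v}d+o(1)\Bigr)\theta,\qquad \EE_v\sum_{e\in\pi}w_e^{-2}=o(1).
\end{equation}

\emph{Lower bound.} By~\eqref{eq:strand}, $\EE_v\sum_{u\in\pi}1/W_u\le2/\eta$. At most $d/\log d$ ends have $y^+\le d/\log d$. Together with (d), this gives $\EE_v\log(y^+/y)\ge(1-o(1))\log d$. Keep only the good floors in~\eqref{eq:floor} and use $\log(1+1/w)\ge w^{-1}-w^{-2}$. Since $\theta\asymp\log d$, we get
\[
N(d+1,k+1)\ge d^3e^{(6-12\eta-o(1))\theta}N(d,k).
\]
Lemma~\ref{lem:edge} now gives $N(d+1,k)\ge e^{(6-12\eta-o(1))\theta}N(d,k)$.

\emph{Upper bound.} By~\eqref{eq:R} and Markov's inequality, a strand from a good floor $v$ satisfies $R\le2\theta$ and $\sum_{e\in\pi}w_e^{-2}<1$ with probability at least $\eta/2$. Such a strand has no edge of weight one. Lower its weights by one and delete its end. This gives a word $D^\circ$ in which equal weights enter and leave $v$, while the other floors remain balanced. Since $w/(w-1)\le\exp(w^{-1}+2w^{-2})$ for $w\ge2$,
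\[
\mu(D)\PP_v(\pi)\le e^{6\theta+6}\mu(D^\circ)\prod_{e\in\pi}w_e^\circ\Big/\prod_{u\in\pi}W_u^\circ.
\]
Given $(D^\circ,v)$, the pair $(D,\pi)$ is determined by the edges of $\pi$ and the position of its end. By~\eqref{eq:strand} for $D^\circ$, the last quotient has sum at most $1/W_v^\circ\le2/(\eta d)$ over the paths from $v$ to any given floor. Therefore
\begin{equation}\label{eq:remove}
\frac{\eta^2d}8N(d,k)\le e^{6\theta+6}\,\frac{2n}\eta\sum_{(D^\circ,v)}\mu(D^\circ).
\end{equation}

Next delete the $r\le h$ short edges in gap $v-1$, where $r\ge1$, and merge floors $v-1$ and $v$. Of the other edges in that gap, write those entering $v$ just before the merged floor and the rest just after it, keeping the order within each group. The result lies in $\D(d-1,k-r)$. Given the result and $v$, there are $e^{O(h)}$ ways to divide the incident edges between the two floors and to restore the order of the letters in the gap. Balance then determines the total weight $s\le2\eta d$ of the deleted edges. For $z=e^{-M/\alpha}$ with $M\ge1$, Lemma~\ref{lem:law}(i) gives
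\[
\sum_{w_1+\cdots+w_r=s}\prod_iw_i^2\le z^{-s}f(z)^{r-1}\max_ww^2z^w\le e^{5M\eta\theta}\alpha^2\bigl(2\alpha^3/M^3\bigr)^{r-1}.
\]
By Lemma~\ref{lem:edge}, $N(d-1,k-r)\le(C/\alpha^3)^rN(d-1,k)$. Take for $M$ a large absolute constant and sum over $r$ and $v$. This gives
\[
\sum_{(D^\circ,v)}\mu(D^\circ)\le\frac{Cd}\alpha\,e^{C\eta\theta}N(d-1,k).
\]
Both $n/d$ and $d/\alpha$ are $O(\theta)$, so~\eqref{eq:remove} yields $N(d,k)\le e^{(6+C\eta+o(1))\theta}N(d-1,k)$. Letting $\eta\to0$ in the two bounds completes the proof.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}
We first treat the range in which $k$ is much larger than $d\log d$. Here the bound~\eqref{eq:crude} is strong enough.

\begin{proposition}\label{prop:dense}
If $\theta/\log d\to\infty$, then $S(d,k)\sim N(d,k)$.
\end{proposition}

\begin{proof}
We may assume $\alpha>1$. Consider unions of two possibly reducible curves of types $(d_1,k_1)$ and $(d_2,k_2)$, with $d_1\ge d_2$. Put $\sigma_i=d_i/d$. Evaluating at $q^{1/\sigma_i}$ and using Lemma~\ref{lem:law}(i) gives $\Psi(d_i,k_i)\le(\sigma_i^3T(q))^{k_i}q^{-d(d_i-1)/2}$. By~\eqref{eq:crude} and Proposition~\ref{prop:lower}, the number of these unions is at most
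\[
n^{5d}\binom k{k_1}\sigma_1^{3k_1}\sigma_2^{3k_2}\Psi(d,k)\le\sigma_1^{2k_1}\sigma_2^{2k_2}e^{o(k)}N(d,k).
\]
Fix a small $\gamma>0$. The unions with $d_2\ge\gamma d$ or $k_2\ge k/2$ are therefore negligible. Every remaining reducible curve has a component of type $(d_1,k_1)$ whose complement has $1\le d_2<\gamma d$ and $k_2<k/2$. We claim that in this case
\begin{equation}\label{eq:absorb}
N(d_1,k_1)\le e^{-\theta d_2/3}(C/\alpha^3)^{k_2}N(d,k).
\end{equation}
For $d_1\le d'<d$, inequality~\eqref{eq:floorcrude} and Lemma~\ref{lem:edge} give
\[
N(d'+1,k_1)\ge c'e^{\theta}N(d',k_1-1)\ge e^{2\theta/3}N(d',k_1).
\]
If $\alpha\ge2$, apply this $d_2$ times and then add $k_2$ edges by Lemma~\ref{lem:edge}. If $\alpha<2$, put $m=\lceil k_2/d_1\rceil$. Since $k_2\le\binom{d_2}2$, we have $m\le d_2/2$. Apply the inequality $d_2-m$ times and then Lemma~\ref{lem:top} $m$ times. This proves~\eqref{eq:absorb}.

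By~\eqref{eq:crude} and~\eqref{eq:absorb}, the number of remaining reducible curves, divided by $N(d,k)$, is at most
\[
\sum_{1\le d_2<\gamma d}\bigl(n^5e^{-\theta/3}\bigr)^{d_2}\sum_{k_2}\frac{(Cn/\alpha^3)^{k_2}}{k_2!}\Psi(d_2,k_2).
\]
Evaluating at $\exp(-1/(\alpha\sqrt{\sigma_2}))$ gives $\Psi(d_2,k_2)\le(4\alpha^3\sigma_2^{3/2})^{k_2}\exp(k\sigma_2^{3/2})$. The inner sum is thus at most $\exp(Ck\sigma_2^{3/2})\le\exp(C\sqrt\gamma\,\theta d_2)$. For small $\gamma$ the total is at most $\sum_{d_2\ge1}(n^5e^{-\theta/6})^{d_2}$, which tends to zero.
\end{proof}

For smaller $k$ we use~\eqref{eq:exp}. We say that a component of type $(d',k')$ has $k'$ edges. A line has $A(1,0)=\frac12$, and a conic has $A(2,1)=\frac1{120}$.

\begin{lemma}\label{lem:components}
Let $k\to\infty$ and $k^{-O(1)}\le x\le k^{8/5}$. Put
\[
\lambda=\log\frac{k^2}x,\qquad t=\frac{72\pi^2}{e^2}\,\frac{k^2}{\lambda^6}.
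\]
\begin{enumerate}[label=\textup{(\roman*)}]
\item For every $B>0$ there is $\gamma>0$ such that, for $0<u\le Bk^{-2}\log^6k$,
\[
\sum_{d'\ge3,\ k'\le\gamma k}A(d',k')x^{d'}u^{k'}=O(x^3u^2)+o(1).
\]
\item Fix $\gamma>0$. Write $k'=\beta k$ and $d'=6sk'/\lambda$. Uniformly for $\gamma\le\beta\le1$ and all $s$,
\[
A(d',k')x^{d'}t^{-k'}\le\bigl(\beta^2se^{1-s}\bigr)^{k'}e^{o(k)},
\]
with equality if $s\to1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $k'\ge1$ and $n'=2d'+k'$. We may assume $d'\le k'+1$. Proposition~\ref{prop:upper}, inequality~\eqref{eq:Psi}, and $n'!\ge(k'/e)^{k'}k'^{\,2d'}$ give
\begin{equation}\label{eq:A}
A(d',k')\le(n'/d')^{Cd'}\left(\frac{\pi^2e^4}{648}\,\frac{d'^{\,6}}{k'^{\,4}}\right)^{k'}k'^{\,-2d'}.
\end{equation}
The first factor is at most $C^{k'}$. By Proposition~\ref{prop:lower}, equality holds up to $e^{o(k')}$ when $k'/d'\to\infty$ and $k'=o(d'^{\,2})$.

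For $k'\le k^{9/10}$, a term in (i) is at most $(Cxu)^{d'}(Cuk'^{\,2})^{k'-d'}$. Both bases tend to zero and $k'\ge d'-1$, so these terms sum to $O((xu)^3/u)$. For $k^{9/10}<k'\le\gamma k$, we have $x/k'^{\,2}\le k^{-1/5}$ and $d'^{\,6k'}k^{-d'/5}\le(30k'/\log k)^{6k'}$. The term is then at most $(CB\gamma^2)^{k'}$, which is at most $2^{-k'}$ for small $\gamma$. This proves (i).

In the notation of (ii), inequality~\eqref{eq:A} reads
\[
A(d',k')x^{d'}t^{-k'}\le(n'/d')^{Cd'}\beta^{-2d'}\bigl(\beta^2(se^{1-s})^6\bigr)^{k'}.
\]
Here $se^{1-s}\le1$. If $s\le\sqrt\lambda$, the first two factors are $e^{o(k)}$. Otherwise they are $e^{O(k')}$ and are absorbed by five of the six powers of $se^{1-s}$.
\end{proof}

Give a component of type $(d',k')$ the \emph{mass} $A(d',k')x^{d'}t^{-k'}$. Give a multiset of types the product of its masses, divided by the factorials of its multiplicities. By~\eqref{eq:exp}, the probability that a random curve has a given multiset of component types, with totals $(d,k)$, is proportional to its mass. We call a component \emph{large} if $k'>\gamma k$, with $\gamma$ supplied by Lemma~\ref{lem:components}(i), and \emph{small} otherwise.

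\begin{proof}[Proof of Theorem~\ref{thm:main}]
Passing to subsequences, we may assume that $k/(d\log d)\to c\in[0,\infty]$. Proposition~\ref{prop:dense} covers $c=\infty$. For $0<c<\frac13$, Theorem~\ref{thm:ratio} gives
\[
S(d,k)\ge\binom n2N(d-1,k)=d^{2-6c+o(1)}N(d,k),
\]
so $N/S\to0$. For $c=0$ we may assume $k\ge d-1$. Put $d_1=\lfloor d/M\rfloor$ for a large constant $M$. By Propositions~\ref{prop:upper} and~\ref{prop:lower} and by~\eqref{eq:Psi}, $N(d_1,k)\ge e^{-O(k)}N(d,k)$. There are at least $(d-d_1)!$ ways to join $2(d-d_1)$ points in pairs by lines. Hence $S/N\ge e^{-O(k)}(d-d_1)!\to\infty$.

It remains to describe a random curve for $0<c<\infty$. Take
\[
x=\min\bigl(d,\,k^2e^{-6k/d}\bigr),\qquad d_*=6k/\lambda\sim\min(6c,1)\,d.
\]
Then $d_*\le d$, and $x=d$ unless $d_*=d$. By Lemma~\ref{lem:components}(ii), one component of type $(\lfloor d_*\rfloor,k)$ together with lines has mass at least $e^{-o(k)}$.

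Suppose that the small components other than lines have total type $(d_0,k_0)$. Apply Lemma~\ref{lem:components}(i) with $xd^{1/10}$ in place of $x$ and with $u=2/t$. The total mass of all such collections of small components, with any number of lines, is at most
\[
2^{-k_0}d^{-d_0/10}e^{O(d)}.
\]
There are at most $1/\gamma$ large components, so their types can be chosen in $e^{o(k)}$ ways. Their mass is at most $\prod_i(\beta_i^2s_ie^{1-s_i})^{\beta_ik}e^{o(k)}$. Comparing with the lower bound, we find that with high probability $k_0=o(k)$, $d_0=o(d)$, and there is exactly one large component, which has $\beta\to1$ and $s\to1$. Its degree is $(1+o(1))d_*$. This proves (i).

Now let $c>\frac16$, so that the large component has type $(d_1,k_1)$ with $d_1\sim d$ and $k_1\sim k$. For all such types, Theorem~\ref{thm:ratio} and Lemma~\ref{lem:edge} give
\begin{equation}\label{eq:Aratio}
\frac{A(d_1-1,k_1)}{A(d_1,k_1)}=d^{2-6c+o(1)},\qquad
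\frac{A(d_1,k_1)}{A(d_1,k_1+1)}\le u:=\frac{Cn}{\alpha^3}=O(k^{-2}\log^6k).
\end{equation}
Remove a small component of a given type $(d',k')$ and add its degree and edges to those of the large component. This map on multisets is injective. By~\eqref{eq:Aratio}, the probability that some small component is not a line is at most
\[
o(1)+\sum_{d'\ge2,\ k'=o(k)}A(d',k')\bigl(d^{2-6c+o(1)}\bigr)^{d'}u^{k'}.
\]
The conic term is $d^{2-12c+o(1)}$, and the other terms sum to $o(1)$ by Lemma~\ref{lem:components}(i). So with high probability the curve consists of one large component and $j=o(d)$ lines. The probability $P_j$ of this outcome is proportional to $A(d-j,k)/(2^jj!)$, and~\eqref{eq:Aratio} gives
\[
\frac{P_{j+1}}{P_j}=\frac{d^{2-6c+o(1)}}{j+1}.
\]
Thus, with high probability, $j=d^{2-6c+o(1)}$ if $c<\frac13$ and $j=0$ if $c>\frac13$. This proves (ii) and the remaining case of~\eqref{eq:main}.
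\end{proof}

\section{The birth of the large component}\label{sec:birth}
For $k=0$ every curve is a union of lines, and for $k=1$ two of the lines are replaced by a conic. We now determine when a component of large genus becomes more likely than a collection of conics. Let $\beta_*=0.9404\ldots$ be the positive root of $1-\beta=e^{-3\beta}$, and set
\[
\kappa_*=\left(\frac{e^{3\beta_*}}{1574640\,\pi^2\beta_*^2}\right)^{1/3}=0.01069\ldots.
\]

\begin{theorem}\label{thm:birth}
Let $k\sim\kappa\,d^{2/3}\log^2d$ with $\kappa>0$. If $\kappa<\kappa_*$, then with high probability a random curve has $(1-o(1))k$ conics, and the genera of its components sum to $o(k)$. If $\kappa>\kappa_*$, then with high probability it has a component of genus at least $(\beta_*-o(1))k$.
\end{theorem}

\begin{proof}
Take $x=2d$. Then $\lambda\sim\frac13\log d$ and
\[
\frac{30kt}{ed^2}\longrightarrow\Lambda:=1574640\,\pi^2e^{-3}\kappa^3.
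\]
The number $j$ of lines is at least $d-2k$, so their mass is $d^j/j!=e^{d+o(k)}$. We discard the common factor $e^d$. One conic has mass $d^2/(30t)$, so $(1-\beta)k$ conics have mass $(\Lambda(1-\beta))^{-(1-\beta)k}e^{o(k)}$. If the other $\beta k$ edges form one component with $s\to1$, Lemma~\ref{lem:components}(ii) gives total mass $e^{k\varphi(\beta)+o(k)}$, where
\[
\varphi(\beta)=2\beta\log\beta-(1-\beta)\log\bigl(\Lambda(1-\beta)\bigr).
\]

For an upper bound, fix a small $b>0$ and apply Lemma~\ref{lem:components}(i) with $u=1/(b^2t)$. Since $x^3u^2=O(k^2/d)=o(k)$, the collections of small components of degree at least three with $k_0$ edges have total mass at most $b^{2k_0}e^{o(k)}$. Consider the curves with $(1-\beta)k$ conics in which the largest number of edges in any other component is $\beta_1k$. By Lemma~\ref{lem:components}(ii), their total mass is at most
\[
\exp\Bigl(k\varphi(\beta)+2\beta k\log\frac{\max(\beta_1,b)}\beta+o(k)\Bigr).
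\]
The middle term is at most $bk$, and $b$ is arbitrary. Hence, with high probability, $\beta$ is within $o(1)$ of a maximizer of $\varphi$ and $\beta_1=\beta-o(1)$. If $\beta$ stays away from zero, the factor $se^{1-s}$ in Lemma~\ref{lem:components}(ii) forces $s\to1$. The largest component then has degree $o(k)$ and genus $(\beta-o(1))k$.

Finally, $\varphi(\beta)-\varphi(0)=\beta(\log\Lambda-\psi(\beta))$, where
\[
\psi(\beta)=\frac{1-\beta}\beta\log(1-\beta)-2\log\beta,\qquad
\psi'(\beta)=-\frac{\log(1-\beta)+3\beta}{\beta^2}.
\]
Thus $\psi$ has its minimum at $\beta_*$, with $e^{\psi(\beta_*)}=e^{3\beta_*-3}/\beta_*^2$. This is the value of $\Lambda$ at $\kappa=\kappa_*$. For $\kappa<\kappa_*$ the only maximizer of $\varphi$ is $0$, and for $\kappa>\kappa_*$ every maximizer is at least $\beta_*$.
\end{proof}

We have located the threshold in Theorem~\ref{thm:main} to first order only. It remains open to find the width of the critical window and to decide whether the number of lines has a Poisson limit there.

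\end{document}
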